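\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\Sol}{\mathbb S}
\newcommand{\rL}{\mathbb L}
\newcommand{\cD}{{\cal D}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cK}{{\cal K}}
\newcommand{\ka}{\varkappa}
\newcommand{\epr}{\hfill$\blacksquare$\par\medskip}

\begin{document}
\title{Structural Adaptation to Unknown Differential Equations under $\rL_p$--losses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Additive, single--index, multi--index and projection pursuit functions all solve systems of linear partial differential equations with constant coefficients. We prove the dimensionality reduction principle for every such system and every $\rL_p$--loss. The minimax rate over smooth solutions is the classical one, with the dimension replaced by a rational number determined by the characteristic variety, and with an explicit logarithmic factor. Outside the nearly parametric case, one estimator attains this rate without knowing the system. In the uniform norm, simultaneous adaptation to smoothness is free when smoothness is measured in $\rL_2$, but costs a power of the noise level for H\"older solutions of the wave equation. For sums of ridge functions of inhomogeneous smoothness we obtain exact adaptive rates at all non--critical $p$, which answers a question of Lepski and Serdyukova. The estimators come from an $\rL_p$--norm oracle inequality for selection among nonlinear estimators.
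\end{abstract}

\noindent{\bf Keywords:} structural adaptation, oracle inequalities, minimax risk, effective dimension, characteristic variety

\noindent{\bf AMS Subject Classification:} 62G05, 62G20, 35E20

\section{Introduction}
\subsection{Motivation}
We observe a real function of $d$ variables in Gaussian white noise,
\begin{equation}\label{model}
Y(dx)=F(x)\,dx+\e W(dx),\qquad x\in\cD=(-1,1)^d,
\end{equation}
and wish to recover it on $\cD_0=[-1/2,1/2]^d$. The loss is the norm $\|\cdot\|_p$ of $\rL_p(\cD_0)$, with $p\in[1,\infty]$ fixed. For a class $\F$ put
\[
\cR[\tilde F;\F]=\sup_{F\in\F}\E_F\|\tilde F-F\|_p,\qquad
\cR^*_\e[\F]=\inf_{\tilde F}\cR[\tilde F;\F].
\]
Throughout, $\e$ is small and $l_\e=\ln(1/\e)$.

Fix an integer $\ell$, which will bound all smoothness indices. For $0<\beta<\ell$, $q\in[1,\infty]$ and an open convex set $\Omega$, the Nikol'skii ball $\N_q(\beta,\Omega)$ consists of the functions with
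\[
\|f\|_{\rL_q(\Omega)}\le1,\qquad
\|\Delta_h^\ell f\|_{\rL_q(\Omega\cap(\Omega-\ell h))}\le|h|^\beta\quad(|h|\le1),
\]
where $\Delta^\ell_h$ is the difference of order $\ell$. For $q=\infty$ we take $f$ continuous and get a H\"older--Zygmund ball. The minimax rate on $\N_p(\beta,\cD)$ is $\e^{2\beta/(2\beta+d)}$ for $p<\infty$, and $(\e\sqrt{l_\e})^{2\beta/(2\beta+d)}$ for $p=\infty$. It deteriorates quickly with $d$. The heuristic principle of Stone \cite{stone} says that a structural assumption should replace $d$ by the effective dimension of the structure.

\subsection{Structural adaptation}
The principle has been verified one model at a time. Many models, however, have a common form.
\begin{itemize}
\item[(i)] {\em [Sums of ridge functions.]} Let $F(x)=\sum_{i=1}^Jf_i(A_ix)$ with matrices $A_i$. This covers the single--index, multi--index, additive, interaction and projection pursuit models, and the additive multi--index model of Goldenshluger and Lepski \cite{GL}. Here $\partial_{v_1}\cdots\partial_{v_J}F=0$ whenever $v_i\in\ker A_i$.
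\item[(ii)] {\em [Varying coefficients.]} If $F(x)=\sum_{i\ge2}x_if_i(x_1)$, then $\partial_i\partial_jF=0$ for $i,j\ge2$.
\item[(iii)] {\em [Physical fields.]} $F$ solves the wave, plate or heat equation, possibly with unknown constants.
\end{itemize}
In each case
\begin{equation}\label{pde}
P(\partial)F=0\ \hbox{ in }\cD,\qquad P\in\cP,
\end{equation}
in the sense of distributions, for a finite set $\cP$ of real polynomials. We take (\ref{pde}) as the definition of a structure, and ask three questions. What is the effective dimension of an arbitrary system? Is the corresponding rate attainable when the system is unknown? Is it still attainable when the smoothness is unknown too?

\subsection{$\rL_p$--norm oracle inequalities}
The oracle inequality of \cite{GL} concerns linear estimators whose kernels commute and are bounded in $\rL_1$. These restrictions matter here. Linear estimators are suboptimal under inhomogeneous smoothness, and rate optimal convolution kernels for waves cannot be bounded in $\rL_1$ (Remark~\ref{rem:L1}). We therefore select among arbitrary estimators, each attached to a convex class. The price of selection is governed by a modulus of continuity between pairs of classes.

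\subsection{Objective of the paper}
We attach to each system a rational number $s\in[0,d]$ and an integer $t\ge0$. They describe how many real frequencies lie near its characteristic variety. Our main result, Theorem~\ref{th:pde}, states that for $s>0$ the minimax rate over solutions in $\N_p(\beta,\cD)$ is
\begin{equation}\label{psi}
\psi_\e=\begin{cases}
(\e\, l_\e^{t/2})^{2\beta/(2\beta+s)},&p<\infty,\\
(\e\, l_\e^{(t+1)/2})^{2\beta/(2\beta+s)},&p=\infty.
\end{cases}
\end{equation}
The rate is attained by an estimator whose only information on the system is a bound on its order. The dimension $s$ need not be an integer.

The answer to the third question depends on how smoothness is measured (Theorem~\ref{th:joint}). For $\rL_2$--smoothness, joint adaptation is free in the uniform norm and for $p<2+4\beta/s$. For H\"older smoothness it fails in the uniform norm by a power of $\e$, already for two classes. This obstruction does not occur in model (i). There we adapt to all directions, dimensions and Nikol'skii indices at once, with any fixed number of terms and no nondegeneracy condition (Theorem~\ref{th:ridge}).

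\subsection{Connection to other works}
\paragraph*{\underline{Structural models.}}
For $p=2$ the principle was established in \cite{stone} for additive models and in \cite{chen} for projection pursuit. The paper \cite{GL} treats the additive multi--index model with H\"older components and $p=\infty$. Lepski and Serdyukova \cite{LS} study a single index in $d=2$ with a Nikol'skii link function. They lose a logarithmic factor when $p\le q(2\beta+1)$, and leave optimal adaptation in this zone open. Theorem~\ref{th:ridge} settles the problem for $p<q(2\beta+1)$. Adaptation over anisotropic Nikol'skii classes with known axes is studied in \cite{lepski15}.

\paragraph*{\underline{Differential constraints.}}
Adaptation to an unknown ordinary differential operator is treated in \cite{GN}. Adaptive filtering \cite{JN,HJNO} extends this to signals reproduced by a filter of nearly parametric variance. Its price is polynomial in the normalized norm of the filter, which for $s>0$ is a power of $1/\e$. For a known operator, \cite{DBBB} bounds the $\rL_2$--risk through the eigenvalues of an associated kernel. We know of no earlier determination of the minimax rate for general systems, even for known $\cP$ and $p=2$.

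\paragraph*{\underline{Oracle approach and other tools.}}
Our selection rule has the form introduced in \cite{GL}. Comparing two estimators through a norming functional is the idea of \cite{DL,gold09}. The between--class modulus was introduced for linear functionals by Cai and Low (see \cite{CL}), and Lemma~\ref{lem:HB} is the duality of optimal recovery \cite{donoho}. The thresholds in Theorem~\ref{th:key} are those of \cite{DJ}. The integration by parts in Section~\ref{sec:kernel} is classical in regularity theory \cite{hormander}, and the projections in Lemma~\ref{lem:alg} are in the spirit of \cite{JKS}.

Section~\ref{sec:rule} contains the selection rule and Section~\ref{sec:pde} the results on structural models. The theorems are proved in Section~\ref{sec:proofs}, and the auxiliary statements in the Appendix.

\section{General selection rule}\label{sec:rule}
\subsection{Preliminaries}
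We write $\|\cdot\|_\cD$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $\rL_2(\cD)$. Positive constants $c,C$ do not depend on $\e$.

Let $\F_\theta$, $\theta\in\Theta$, be $N$ convex subsets of $\rL_2(\cD)$, symmetric about zero. Their elements satisfy $\|F\|_p\le B$, and are continuous on $\cD_0$ if $p=\infty$. Put
\[
\omega_{\theta,\nu}(\delta)=\sup\{\|H\|_p:\ H\in\F_\theta+\F_\nu,\ \|H\|_\cD\le\delta\}.
\]
We suppose that positive numbers $\delta$ and $r_\theta$ are given such that
\begin{itemize}
\item[{\bf (M)}] $\omega_{\theta,\nu}(\delta)\le r_\theta+r_\nu$ for all $\theta,\nu\in\Theta$.
\end{itemize}

\begin{lemma}\label{lem:HB}
Assume (M), and put $r=r_\theta+r_\nu$. For each $H_0\in\F_\theta+\F_\nu$ there is $u$ with $\|u\|_\cD\le r/\delta$ such that
\[
|\langle u,H_0\rangle|\ge\|H_0\|_p-r,\qquad
|\langle u,H\rangle|\le\|H\|_p+r\quad\forall H\in\F_\theta+\F_\nu .
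\]
\end{lemma}
\noindent{\bf Proof.} Let $g$ be the gauge of $\F_\theta+\F_\nu$ on its linear span. By (M) and homogeneity, $\|H\|_p\le rg(H)+(r/\delta)\|H\|_\cD$. Take a linear functional dominated by $\|\cdot\|_p$ and equal to $\|H_0\|_p$ at $H_0$. By the Hahn--Banach theorem it is the sum of two functionals, dominated by $rg$ and by $(r/\delta)\|\cdot\|_\cD$. Let $u$ represent the second one.\epr

\subsection{Selection rule}
Adding and subtracting an independent white noise of level $\e$, we obtain independent observations $Y_1,Y_2$ of the form (\ref{model}) with level $\sqrt2\e$. Let $\hat F_\theta$ be any estimator based on $Y_1$ that takes countably many values, all in $\F_\theta$. Let $u_{\theta,\nu}=u_{\nu,\theta}$ be given by Lemma~\ref{lem:HB} for $H_0=\hat F_\theta-\hat F_\nu$, with $u_{\theta,\theta}=0$. Define
\[
Z_{\theta,\nu}=\Bigl|\int u_{\theta,\nu}\,dY_2-\langle u_{\theta,\nu},\hat F_\theta\rangle\Bigr|,\qquad
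\Gamma_\theta=\max_{\nu}\,(Z_{\theta,\nu}-3r_\nu)_++4r_\theta .
\]
Let $\hat\theta$ minimize $\Gamma_\theta$, and put $\hat F=\hat F_{\hat\theta}$. Averaging over the added noise removes the randomization and does not increase the risk.

\subsection{Basic result}
\begin{theorem}\label{th:basic}
Under (M), for every $\theta\in\Theta$ and $F\in\F_\theta$,
\[
\E_F\|\hat F-F\|_p\le3\,\E_F\|\hat F_\theta-F\|_p+14\,r_\theta+2BN^2e^{-\delta^2/(4\e^2)} .
\]
\end{theorem}

In our applications $B\le1/\e$ and $N\le\e^{-a}$ for a constant $a$, and we take $\delta=2\e\sqrt{(2a+2)l_\e}$. For $\hat F_\theta$ we use an estimator that is minimax up to $\e$, moved to a nearly closest point of a countable dense subset of $\F_\theta$. Up to $\e$, the move at most doubles the error. Hence
\begin{equation}\label{cor}
\cR[\hat F;\F_\theta]\le6\,\cR^*_{\sqrt2\e}[\F_\theta]+14\,r_\theta+C\e,\qquad\theta\in\Theta .
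\end{equation}

\begin{remark}
Condition (M) is close to necessary. If $\|F-G\|_\cD\le\e$, the two--point bound gives, for every estimator,
\begin{equation}\label{two}
\E_F\|\tilde F-F\|_p+\E_G\|\tilde F-G\|_p\ge\tfrac12\|F-G\|_p .
\end{equation}
So if risks $r_\theta$ are attainable simultaneously, then $\omega_{\theta,\nu}(\e)\le2(r_\theta+r_\nu)$.
\end{remark}

\subsection{Key adaptive inequality}
We regard $\cD$ as a subset of the torus $\T=[-\pi,\pi]^d$. Fix $\chi\in C_c^\infty(\cD)$ with $0\le\chi\le1$ and $\chi=1$ on $[-3/4,3/4]^d$. We take it in the Gevrey class of order two, so that for some $\ka\ge1$ and all multi--indices $\gamma$
\begin{equation}\label{gevrey}
\sup|\partial^\gamma\chi|\le C(\ka/4)^{|\gamma|}(|\gamma|!)^2 .
\end{equation}

Fix $J,M\ge1$, and let $j_*=\lceil4\log_2(1/\e)\rceil$. A {\em scale} is a sequence $K=(K_j)_{0\le j\le j_*}$ of real convolution operators on $\T$. We denote their kernels by the same letters.
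\begin{itemize}
\item[{\bf (K)}] $\cK$ is a family of at most $\e^{-M}$ scales. Each $K_j$ has operator norm at most $M$ on $\rL_2(\T)$, and
\[
\|K_j\|_{\rL_2(\T)}^2\le M2^j,\qquad\|K_j(\cdot+h)-K_j\|_{\rL_2(\T)}\le\e^{-M}|h|^{1/2}.
\]
\end{itemize}

\begin{definition}
A continuous function $G$ on $\T$ is of type $(K,\alpha,q,L)$, where $K\in\cK$, if
\[
\|\Pi(I-K_j)G\|_q\le L2^{-j\alpha},\qquad\|\Pi(I-K_j)G\|_\infty\le L2^{-j(\alpha-1/q)}
\]
for all $j\le j_*$ and every product $\Pi$ of fewer than $2J$ operators $I-K'_{j'}$ with $K'\in\cK$.
\end{definition}

Call $(\alpha,q)$ {\em critical} if $p=q(2\alpha+1)<\infty$. For other pairs with $\alpha>1/q$ put
\[
\varphi(\e;\alpha,q)=\begin{cases}
\e^{2\alpha/(2\alpha+1)},&p<q(2\alpha+1),\\[1mm]
(\e\sqrt{l_\e})^{\frac{\alpha-1/q+1/p}{\alpha-1/q+1/2}},&p>q(2\alpha+1)\ \hbox{ or }\ p=\infty .
\end{cases}
\]
We call these two cases {\em regular} and {\em sparse}.

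\begin{theorem}\label{th:key}
Under (K) there is an estimator $\hat F$ with the following property. Suppose that $\|F\|_\infty\le1/\e$ and $\chi F=G_1+\dots+G_J$, where $G_i$ is of type $(K^i,\alpha_i,q_i,L_i)$. Suppose that $1/q_i<\alpha_i\le\ell$, $1\le L_i\le1/\e$, and that no pair $(\alpha_i,q_i)$ is critical. Then, for small $\e$,
\[
\E_F\|\hat F-F\|_p\le C\sum_{i=1}^JL_i\,\varphi(\e/L_i;\alpha_i,q_i).
\]
The constant and the threshold for $\e$ depend on $d,p,\ell,J,M$ and, locally uniformly, on the pairs $(\alpha_i,1/q_i)$.
\end{theorem}

\section{Adaptive estimation of solutions of unknown equations}\label{sec:pde}
\subsection{Problem formulation}
Let $\cP$ be a system of order at most $m$. Denote by $\Sol_q(\cP,\beta)$ the set of solutions of (\ref{pde}) in $\N_q(\beta,\cD)\cap\rL_2(\cD)$. Put $e_\zeta(x)=e^{i\zeta\cdot x}$ and
\[
V=\{\zeta\in\C^d:\ P(i\zeta)=0\ \ \forall P\in\cP\},\qquad\rho(\xi)={\rm dist}(\xi,V),\quad\xi\in\R^d .
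\]
We call $V$ the characteristic variety; lower order terms are retained in its definition. The function $e_\zeta$ is a solution exactly when $\zeta\in V$. We assume $V\ne\emptyset$, since otherwise zero is the only solution. Let
\[
v(R,\lambda)={\rm vol}\{\xi\in\R^d:\ |\xi|\le\lambda,\ \rho(\xi)\le R\}.
\]

\begin{lemma}\label{lem:vol}
There are a rational number $s\in\{0\}\cup[1,d]$, an integer $t\ge0$ and constants $R_0,C$, depending on $\cP$, such that
\[
v(R,\lambda)\le CR^C\lambda^s\ln^t\lambda\quad(R,\lambda\ge2),\qquad
v(R_0,\lambda)\ge C^{-1}\lambda^s\ln^t\lambda\quad(\lambda\ge C).
\]
\end{lemma}

We call $s$ the {\em effective dimension} of $\cP$. Since $\rho$ is $1$--Lipschitz, the upper bound also holds for the number of integer points in the same set.

\paragraph*{\underline{Examples.}}
In model (i), $V$ is the union of the complexified row spaces, so $s=\max_i{\rm rank}\,A_i$. In model (ii), $s=1$. Now write $\xi=(\xi_1,\xi')$, with time as the first coordinate. For the wave equation $\{\rho\le R\}$ is a layer of bounded width around the cone $|\xi_1|=|\xi'|$, so $s=d-1$. For the plate equation $\partial_1^2F+(\sum_{i\ge2}\partial_i^2)^2F=0$ it is such a layer around the paraboloids $\xi_1=\pm|\xi'|^2$, so $s=d/2$. For the Laplace and heat equations $\rho(\xi)\to\infty$ as $|\xi|\to\infty$, so $s=0$. In all these examples $t=0$.

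\begin{proposition}[Minimax lower bound]\label{prop:low}
Let $s>0$. If $p,q<\infty$, or if $p=q=\infty$, then $\cR_\e^*[\Sol_q(\cP,\beta)]\ge c\psi_\e$. If $p=\infty$ and $\beta>s/2$, then
\[
\cR_\e^*[\Sol_2(\cP,\beta)]\ge c\tilde\psi_\e,\qquad
\tilde\psi_\e:=l_\e^{t/2}(\e\sqrt{l_\e})^{1-s/(2\beta)} .
\]
\end{proposition}

\subsection{Kernel construction}\label{sec:kernel}
Let ${\cal I}$ be the ideal of complex polynomials generated by $P(i\,\cdot)$, $P\in\cP$, and let $D=-i\partial$. Then $Q(D)F=0$ for every solution $F$ and every $Q\in{\cal I}$. Near a frequency far from $V$, some element of the ideal is almost constant.

\begin{lemma}\label{lem:alg}
There are $\mu$ and $C_0\ge1$, depending only on $d$ and $m$, such that for every $k\in\R^d\setminus V$ some $Q\in{\cal I}$ of degree at most $\mu$ satisfies $Q(k)=1$ and $|\partial^\gamma Q(k)|\le C_0\rho(k)^{-|\gamma|}$ for all $\gamma$.
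\end{lemma}

Let $k\in\mathbb Z^d$, $Q\in{\cal I}$ and $T=1-Q(k-D)$. Integration by parts shows that a solution satisfies
\begin{equation}\label{parts}
\int Fe_{-k}\,g=\int Fe_{-k}\,Tg\qquad\forall g\in C_c^\infty(\cD).
\end{equation}
Hence $\int e_{-k}(T^n\chi)\,dY$ is an unbiased estimator of $\int\chi Fe_{-k}$ for every $n$. We choose $Q$ and $n$ to make its variance small.

\subsection{Properties of the kernel}
For a differential operator $S=\sum s_\gamma\partial^\gamma$ with constant coefficients, and a function $G$ on $\cD$, put
\[
|S|_\ka=\sum_\gamma|s_\gamma|\,\ka^{|\gamma|}(|\gamma|!)^2,\qquad
b_k(G)=\sum_\gamma\frac{|\int Ge_{-k}\,\partial^\gamma\chi|}{\ka^{|\gamma|}(|\gamma|!)^2}.
\]
Call $Q$ {\em $R$--flat at $k$} if $\deg Q\le\mu$, $Q(k)=1$ and $|\partial^\gamma Q(k)|\le2C_0R^{-|\gamma|}$ for all $\gamma$.

Fix a smooth even function $\phi:\R^d\to[0,1]$, equal to $1$ on $|\xi|\le1$ and to $0$ on $|\xi|\ge2$. Let $E_\lambda$ be the Fourier multiplier $\phi(k/\lambda)$ on $\T$. We use the standard approximation property of Besov spaces \cite{triebel}: if $F\in\N_q(\beta,\cD)$ and ${\rm supp}\,g\subset{\rm supp}\,\chi$, then
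\begin{equation}\label{jackson}
\|gF-E_\lambda(gF)\|_{\rL_q(\T)}\le C\|g\|_{C^\ell}\lambda^{-\beta},\qquad\lambda\ge1,
\end{equation}
with $C$ locally bounded in $\beta$.

\begin{lemma}\label{lem:ker}
\begin{itemize}
\item[(a)] $|SS'|_\ka\le|S|_{4\ka}|S'|_{4\ka}$, \ $\|S\chi\|_{C^\mu}\le C|S|_\ka$, \ and \ $|\int Ge_{-k}S\chi|\le|S|_\ka\,b_k(G)$.
\item[(b)] $\sum_kb_k(G)^2\le C\|G\|_\cD^2$. If $G\in\N_2(\beta,\cD)$, then $\sum_{1+|k|\ge\lambda}b_k(G)^2\le C\lambda^{-2\beta}$ for $\lambda\ge1$.
\item[(c)] There is $c_0=c_0(d,m,\ka)>0$ such that, if $Q$ is $R$--flat at $k$ and $T=1-Q(k-D)$, then $|T^n|_{4\ka}\le2^{-n}$ for $0\le n\le c_0\sqrt R$.
\end{itemize}
\end{lemma}

Thus, when the system is known, the $k$th Fourier coefficient of $\chi F$ can be estimated without bias and with standard deviation $C\e2^{-c_0\sqrt{\rho(k)}}$.

\subsection{Optimally adaptive estimators}
Below, the constants implicit in $\asymp$ may depend on the class.

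\begin{theorem}\label{th:pde}
Fix $p\in[1,\infty]$, $\beta\in(0,\ell)$ and $m\ge1$. There is one estimator $\hat F$ such that, for every system $\cP$ of order at most $m$ with $s>0$,
\[
\cR[\hat F;\Sol_p(\cP,\beta)]\asymp\cR_\e^*[\Sol_p(\cP,\beta)]\asymp\psi_\e,
\]
where $\psi_\e$ is given by (\ref{psi}). If $s=0$, its risk is $O(\e\,l_\e^{(t+1)/2})$.
\end{theorem}

We turn to unknown smoothness.

\begin{theorem}\label{th:joint}
(i) Fix $p$ and $m$. There is one estimator $\hat F$ such that, for every system of order at most $m$ with $s>0$ and every $\beta\in(s/2,\ell)$,
\[
\cR[\hat F;\Sol_2(\cP,\beta)]\asymp\cR_\e^*[\Sol_2(\cP,\beta)]\asymp
\begin{cases}\psi_\e,&p<2+4\beta/s,\\ \tilde\psi_\e,&p=\infty .\end{cases}
\]
(ii) Let $d=4$, $p=\infty$, $\ell\ge4$ and $0<\alpha<1$, and let $\cP$ be the wave equation. The classes $\N_\infty(4\alpha,\cD)$ and $\Sol_\infty(\cP,3\alpha)$ both have minimax rate $(\e\sqrt{l_\e})^{2\alpha/(2\alpha+1)}$. On their union the minimax risk is at least $c\,\e^{6\alpha/(5\alpha+4)}$, which is larger by a power of $1/\e$.
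\end{theorem}

\begin{remark}\label{rem:L1}
The functions used in the proof of (ii) stay in their classes under translation. Apply to their difference the identity $I=(I-K)(I-K')+(K+K'-KK')$, with convolution kernels supported in $[-1/4,1/4]^d$ and a standard kernel $K'$ for the first class. It shows that a rate optimal $K$ for the wave class has $\rL_1$--norm at least $\e^{-c}$. So Theorem~\ref{th:pde} cannot be obtained by selecting among such kernels with bounded $\rL_1$--norms.
\end{remark}

Finally consider model (i). Let $A_i$ be $s_i\times d$ matrices with orthonormal rows, $1\le s_i\le d$. Let $\F_{A}$ be the class of functions
\[
F(x)=L\sum_{i=1}^Jf_i(A_ix),\qquad f_i\in\N_{q_i}(\beta_i,\R^{s_i}),\quad s_i/q_i<\beta_i<\ell .
\]

\begin{theorem}\label{th:ridge}
Fix $p$ and $J$. There is one estimator $\hat F$ such that, for all $L>0$ and all $(s_i,\beta_i,q_i)_{i\le J}$ for which no pair $(\beta_i/s_i,q_i)$ is critical,
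\[
\sup_{A}\cR[\hat F;\F_A]\asymp\inf_A\cR^*_\e[\F_A]\asymp\max_{i\le J}\varphi(\e;\beta_i/s_i,q_i).
\]
\end{theorem}

The row spaces may overlap or be arbitrarily close, and $J$ may exceed $d$. The case $p=q_i=\infty$ gives the rate of \cite[Theorem~5]{GL}. The case $d=2$, $J=s_1=1$ is the problem of \cite{LS}.

\begin{remark}
We do not determine the rate at critical pairs, or for $2+4\beta/s\le p<\infty$ in Theorem~\ref{th:joint}(i). We make no claim of computational efficiency.
\end{remark}

\section{Proofs of Theorems~\ref{th:basic}--\ref{th:ridge}}\label{sec:proofs}
Throughout, $\sigma=(1/2-1/p)_+$.

\paragraph*{Proof of Theorem~\ref{th:basic}.}
Condition on $Y_1$. Outside an event of probability at most $N^2e^{-\delta^2/(4\e^2)}$, on which the loss is at most $2B$, all pairs satisfy
\[
\Bigl|\int u_{\theta,\nu}\,dY_2-\langle u_{\theta,\nu},F\rangle\Bigr|\le r_\theta+r_\nu .
\]
Let $F\in\F_\theta$. Then $(F-\hat F_\theta)/2\in\F_\theta\subset\F_\theta+\F_\nu$, and Lemma~\ref{lem:HB} gives $Z_{\theta,\nu}\le\|F-\hat F_\theta\|_p+3(r_\theta+r_\nu)$. Hence $\Gamma_\theta\le\|F-\hat F_\theta\|_p+7r_\theta$. By the same lemma, for every $\nu$,
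\[
\|\hat F_\theta-\hat F_\nu\|_p\le Z_{\theta,\nu}+Z_{\nu,\theta}+r_\theta+r_\nu\le\Gamma_\theta+\Gamma_\nu .
\]
For $\nu=\hat\theta$ the right side is at most $2\Gamma_\theta$. The triangle inequality completes the proof.\epr

\paragraph*{Proof of Theorem~\ref{th:key}.}
1$^0$. {\em The classes.} Round $\alpha_i$ down and $1/q_i$ up to a grid of mesh at most $1/l_\e$, and round $L_i$ up to a power of two. This weakens the type conditions and changes the claimed bound by a bounded factor. For small $\e$ it preserves the inequality $\alpha_i>1/q_i$ and the regular or sparse case.

Let $\theta=(K^i,\alpha_i,q_i,L_i)_{i\le J}$ range over the rounded values with $\alpha_i>1/q_i$. Let $\F_\theta$ be the set of $F\in\rL_2(\cD)$ with $\|F\|_\infty\le1/\e$ for which $\chi F$ has a decomposition of these types. These are at most $\e^{-C}$ convex symmetric classes.

Write $\varphi_i=L_i\varphi(\e/L_i;\alpha_i,q_i)$ and $\alpha_i'=\alpha_i-(1/q_i-1/p)_+$. By H\"older's inequality,
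\begin{equation}\label{biasp}
\|\Pi(I-K^i_j)G_i\|_p\le L_i2^{-j\alpha_i'} .
\end{equation}
The ratio $\alpha_i'/(\alpha_i'+\sigma)$ equals the exponent of $\e$ in $\varphi$ in the sparse case, and strictly exceeds it in the regular case. That exponent is at most $2\alpha_i'$, because $\alpha_i>1/q_i$. Since $2^{-j_*}\le\e^4$ and $\e/L_i\ge\e^2/2$, it follows that
\begin{equation}\label{tail}
L_i2^{-j_*\alpha_i'}\le C\varphi_i .
\end{equation}

2$^0$. {\em Condition (M).} Let $H\in\F_\theta+\F_\nu$ and $\|H\|_\cD\le\delta$. Then $\chi H$ is a sum of $2J$ components. For arbitrary levels $j_i$, the operators commute and
\begin{equation}\label{prod}
I=\prod_i(I-K^i_{j_i})+\sum_iK^i_{j_i}\prod_{i'<i}(I-K^{i'}_{j_{i'}}).
\end{equation}
By (K), $K_j$ maps $\rL_2(\T)$ to $\rL_2$ with norm at most $M$, and to $\rL_\infty$ with norm at most $C2^{j/2}$. So it maps $\rL_2(\T)$ to $\rL_p$ with norm at most $C2^{j\sigma}$. Together with (\ref{biasp}) this gives
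\[
\|H\|_p\le C\sum_{i\le2J}(L_i2^{-j_i\alpha_i'}+\delta2^{j_i\sigma}).
\]
Thus (M) holds with $r_\theta=C\sum_{i\le J}\min_{j\le j_*}(L_i2^{-j\alpha_i'}+\delta2^{j\sigma})$. For the class containing $F$, step 1$^0$ yields
\[
r_\theta\le C\sum_i\bigl\{L_i(\delta/L_i)^{\alpha_i'/(\alpha_i'+\sigma)}+L_i2^{-j_*\alpha_i'}\bigr\}\le C\sum_i\varphi_i .
\]
By (\ref{cor}), it remains to bound the minimax risk when $\theta$ is known.

3$^0$. {\em Known $\theta$, $p=\infty$.} Apply $I-\prod_{i\le J}(I-K^i_{j_i})$ to $\chi\,dY$. The bias is at most $\sum_iL_i2^{-j_i\alpha_i'}$. By (K), (\ref{prod}) and Dudley's bound, the expected supremum of the noise is at most $C\e\sqrt{l_\e}\sum_i2^{j_i/2}$. This is the expression minimized in step 2$^0$.

4$^0$. {\em Known $\theta$, $p<\infty$.} Put $\Pi_j=\prod_{i\le J}(I-K^i_j)$, $\Pi_{-1}=I$ and $g_j=(\Pi_{j-1}-\Pi_j)(\chi F)$. Then
\[
\chi F=\sum_{j=0}^{j_*}g_j+\Pi_{j_*}(\chi F),
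\]
and the last term is controlled by (\ref{biasp}) and (\ref{tail}). Applying $\Pi_{j-1}-\Pi_j$ to $\chi\,dY$, we observe $g_j(x)$ with a centered Gaussian error $\xi_j(x)$ of standard deviation at most $\sigma_j=C\e2^{j/2}$.

Let $j_i$ be the least integer with $2^{j_i(\alpha_i+1/2)}\ge L_i/\e$, and let $j_0=\max_ij_i$. Then $\sigma_{j_i}\le C\varphi_i$. Apply soft thresholding to the observation of $g_j(x)$ at the level $\tau_j=\sigma_j\sqrt{2p(j-j_0)_+}$, and sum over $j$. The error in the $j$th term is at most
\[
\min(|g_j|,2\tau_j)+(|\xi_j|-\tau_j)_+ .
\]
The second part has expected $\rL_p$--norm at most $C\sigma_je^{-(j-j_0)_+}$, and these bounds sum to at most $C\sigma_{j_0}$.

The first part vanishes for $j\le j_0$. For $j>j_0$ it is at most $\sum_i\min(|g_{ij}|,2\tau_j)$, where $g_{ij}=(\Pi_{j-1}-\Pi_j)G_i$. Fix $i$, and drop it from $\alpha_i,q_i,L_i$. If $q\ge p$, the $i$th term has norm at most $CL2^{-j\alpha}$, and the sum over $j>j_i$ is at most $C\varphi_i$. If $q<p$, its norm is at most
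\begin{equation}\label{level}
C(L2^{-j\alpha})^{q/p}\min\bigl\{\sigma_j\sqrt{j-j_i},\ L2^{-j(\alpha-1/q)}\bigr\}^{1-q/p}.
\end{equation}
In the regular case we bound (\ref{level}) by
\[
C\sigma_{j_i}\sqrt{j-j_i}\;2^{(j-j_i)[p-q(2\alpha+1)]/(2p)},
\]
whose sum is at most $C\varphi_i$. In the sparse case we replace $j-j_i$ by $Cl_\e$. The resulting sequence grows geometrically until $2^{j(\alpha-1/q+1/2)}\asymp L/(\e\sqrt{l_\e})$, and then decays geometrically. Its largest term is of order $\varphi_i$. This completes the proof.\epr

\paragraph*{Proof of Theorem~\ref{th:pde}.}
The lower bound is Proposition~\ref{prop:low}.

1$^0$. {\em A finite family.} Put $\Lambda=\lceil\e^{-1-1/\beta}\rceil$ and $\eta=\Lambda^{-3\mu-d-2}$. Equip the complex polynomials of degree at most $\mu$ with the Euclidean norm of their coefficients. Let $\Theta$ be an $\eta$--net of all linear subspaces of this space, the distance being the operator norm of the difference of orthogonal projectors. We may take $N\le\e^{-C}$.

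Let $\theta\in\Theta$ and $k\in\mathbb Z^d$, $|k|\le2\Lambda$. Let $R_k$ be the largest integer $R\in[1,\Lambda]$ for which $\theta$ contains a polynomial $Q_k$ that is $R$--flat at $k$. If there is none, put $R_k=0$. Define
\[
n_k=\lfloor c_0\sqrt{R_k}\rfloor,\quad T_k=1-Q_k(k-D),\quad S_k^\theta=T_k^{n_k},\quad w_k^\theta=2^{-n_k},
\]
with $S_k^\theta=1$ when $n_k=0$. By Lemma~\ref{lem:ker}(c), $|S^\theta_k|_{4\ka}\le w^\theta_k$. Put
\[
N_\theta(\lambda)=1+\sum_{|k|\le2\lambda}(w_k^\theta)^2,\qquad1\le\lambda\le\Lambda .
\]
Let $\F_\theta$ consist of all $F\in\N_p(\beta,\cD)\cap\rL_2(\cD)$ such that
\begin{equation}\label{approx}
\Bigl|\int Fe_{-k}\,(1-S_k^\theta)U\chi\Bigr|\le\e\Lambda^{-d}
\end{equation}
for all $|k|\le2\Lambda$ and all constant coefficient operators $U$ with $|U|_{4\ka}\le2$. This class is convex and symmetric.

2$^0$. {\em Every system is represented.} Given $\cP$, choose $\theta$ within $\eta$ of the subspace $\{Q\in{\cal I}:\deg Q\le\mu\}$. A polynomial that is $1$--flat at a point $|k|\le2\Lambda$ has norm at most $C\Lambda^\mu$. Projecting it from one of the two subspaces onto the other therefore changes its derivatives at $k$ by at most $C\eta\Lambda^{2\mu}$. This quantity is $o(\Lambda^{-\mu})$ and also $o(\e\Lambda^{-d})$.

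If $\rho(k)\ge1$, project the polynomial of Lemma~\ref{lem:alg} onto $\theta$ and divide it by its value at $k$. This shows that $R_k\ge\min(\lfloor\rho(k)\rfloor,\Lambda)$. Summing the bound of Lemma~\ref{lem:vol} over the layers $R\le\rho(k)<R+1$, we get
\begin{equation}\label{count}
N_\theta(\lambda)\le C\lambda^sl_\e^t,\qquad1\le\lambda\le\Lambda .
\end{equation}

Next, $(1-S_k^\theta)U\chi=Q_k(k-D)g$ with $g=\sum_{n<n_k}T_k^nU\chi$, and $\|g\|_{C^\mu}\le C$ by Lemma~\ref{lem:ker}. If $F$ is a solution and $Q_k$ is replaced by its projection into ${\cal I}$, the integral $\int Fe_{-k}Q_k(k-D)g$ vanishes. The replacement changes it by at most $C\eta\Lambda^{2\mu}$. Hence $\Sol_p(\cP,\beta)\subset\F_\theta$.

3$^0$. {\em Condition (M).} Let $\theta,\nu$ be arbitrary, and let $H\in\F_\theta+\F_\nu$ with $\|H\|_\cD\le\delta$. Apply (\ref{approx}) to the first summand of $H$ with $U=1-S_k^\nu$, and to the second with $U=1-S_k^\theta$. We obtain
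\[
\Bigl|\int\chi He_{-k}\Bigr|\le\Bigl|\int He_{-k}(S_k^\theta+S_k^\nu-S_k^\theta S_k^\nu)\chi\Bigr|+2\e\Lambda^{-d}.
\]
By Lemma~\ref{lem:ker}(a), the integral on the right is at most $2(w_k^\theta+w_k^\nu)b_k(H)$ in modulus. The Cauchy--Schwarz inequality and Lemma~\ref{lem:ker}(b) give
\[
\|E_\lambda(\chi H)\|_\infty\le C\delta\,[N_\theta(\lambda)+N_\nu(\lambda)]^{1/2}.
\]
Also $\|E_\lambda(\chi H)\|_2\le\delta$. Interpolating and using (\ref{jackson}),
\[
\|H\|_p\le C\{\lambda^{-\beta}+\delta N_\theta(\lambda)^\sigma+\delta N_\nu(\lambda)^\sigma\}.
\]
Therefore (M) holds with
\[
r_\theta=C\min_{\lambda=1,\dots,\Lambda}\{\lambda^{-\beta}+\delta N_\theta(\lambda)^\sigma\}.
\]
Indeed, $N_\theta$ and $N_\nu$ are nondecreasing, so it suffices to take the smaller of the two minimizers.

4$^0$. {\em Known $\theta$.} Consider the real part of
\[
(2\pi)^{-d}\sum_k\phi(k/\lambda)\,e_k(x)\int e_{-k}\,(S_k^\theta\chi)\,dY .
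\]
By (\ref{approx}) with $U=1$, its mean differs from $E_\lambda(\chi F)$ by at most $C\e$. By Lemma~\ref{lem:ker} and duality, its kernel at each $x$ has $\rL_2$--norm at most $CN_\theta(\lambda)^{1/2}$. For $p<\infty$ this gives
\[
\cR^*_{\sqrt2\e}[\F_\theta]\le C\{\lambda^{-\beta}+\e N_\theta(\lambda)^{1/2}\}.
\]
For $p=\infty$ the last term is multiplied by $\sqrt{l_\e}$, because the supremum of a trigonometric polynomial of degree $2\Lambda$ is comparable to its maximum over $C\Lambda^d$ grid points.

Take $\theta$ from step 2$^0$. If $s>0$, choose $\lambda\asymp\psi_\e^{-1/\beta}$. By (\ref{count}) the last risk is $O(\psi_\e)$. So is $r_\theta$: for $p=\infty$ the expression is the same, and for $p<\infty$ the gain $\lambda^{-s(1/2-\sigma)}$ outweighs the factor $\sqrt{l_\e}$ in $\delta$. If $s=0$, choose $\lambda=\Lambda$. In both cases (\ref{cor}) completes the proof.\epr

\paragraph*{Proof of Theorem~\ref{th:joint}.}
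1$^0$. The lower bounds in (i) are Proposition~\ref{prop:low}. For the upper bounds we may round $\beta$ down to a grid of mesh $1/l_\e$, since the constants below are locally uniform in $\beta$. Put $\alpha=\beta/s\in(1/2,\ell)$ and
\[
w_k=2^{-\lfloor c_0\sqrt{\rho(k)}\rfloor},\qquad a_k=(1+|k|)^{-\beta}w_k^{1/2}.
\]
Summation over the layers of $\rho$, using Lemma~\ref{lem:vol} and $s>0$, gives
\begin{equation}\label{count2}
\#\{k:a_k\ge u\}\le Cu^{-1/\alpha}\ln^t(2/u),\qquad0<u\le1 .
\end{equation}

Let $F\in\Sol_2(\cP,\beta)$ and $f_k=\int\chi Fe_{-k}$. By (\ref{parts}) and Lemmas~\ref{lem:alg} and~\ref{lem:ker}, $|f_k|\le w_kb_k(F)$. On the shell $\lambda\le1+|k|<2\lambda$, the inequality $a_k\le u$ implies $w_k\le C\min(1,u^2\lambda^{2\beta})$. Summing Lemma~\ref{lem:ker}(b) over dyadic shells gives the first of the bounds
\begin{equation}\label{tails}
\sum_{a_k\le u}|f_k|^2\le Cu^2,\qquad\sum_{a_k\le u}|f_k|\le Cu^{1-1/(2\alpha)}\ln^{t/2}(2/u).
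\end{equation}
The second follows from the first and (\ref{count2}), by the Cauchy--Schwarz inequality on the sets $2^{-n-1}u<a_k\le2^{-n}u$. In particular, $\chi F$ is bounded and continuous.

2$^0$. Let $u_j$ be the maximum of $\e^{5\ell}$ and the $2^j$th largest of the numbers $a_k$. Let $K_j$ be the Fourier projection onto $\{k:a_k>u_j\}$. This set has fewer than $2^j$ elements, and it is symmetric because the equations are real. It lies in a ball of radius $\e^{-C}$, since $\beta>1/2$.

To verify (K) we must count these scales. We may assume that $\cP$ is linearly independent, so that it is described by a bounded number of real coefficients. Given $\beta$, the scale is determined by $\e^{-C}$ statements of the form $\rho(k)<R$. By the Tarski--Seidenberg theorem, each is a Boolean combination of boundedly many polynomial inequalities of bounded degree in those coefficients. A family of $n$ polynomials of bounded degree in a bounded number of variables has at most $Cn^C$ sign patterns \cite{PR}. So there are at most $\e^{-C}$ scales, and (K) holds with $M$ independent of $\cP$ and $\beta$.

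By (\ref{count2}), $u_j\le Cl_\e^{t\alpha}2^{-j\alpha}$ for $j\le j_*$. Fourier projections do not increase either sum in (\ref{tails}). Hence $\chi F$ is of type $(K,\alpha,2,L)$ with $L=Cl_\e^{t\alpha}$. Theorem~\ref{th:key} with $J=1$ now gives (i).

3$^0$. The two separate rates in (ii) follow from Theorem~\ref{th:pde}, with $s=4$ and $s=3$. Take $g\in C_c^\infty(\R)$ with $g'(0)=1$. For $x=(x_1,y)\in\R\times\R^3$ put
\[
G_0(x)=\frac{g(x_1+|y|)-g(x_1-|y|)}{2|y|}.
\]
This is the average of $g'(x_1+z\cdot y)$ over unit vectors $z$. So it is a smooth solution of the wave equation, and $G_0(0)=1$. It is supported within a bounded distance of the light cone. Consequently
\[
|\partial^\gamma G_0(x)|\le C_\gamma(1+|x|)^{-1},\qquad\int_{|x|\le2u}G_0^2\le Cu\quad(u\ge1).
\]
For large $\lambda$ and a small constant $c$, define
\[
G(x)=c\lambda^{-3\alpha}G_0(\lambda x),\qquad F(x)=[1-\phi(\lambda^{1-\alpha}x)]\,G(x).
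\]
For $|\gamma|\le\ell$ we have $|\partial^\gamma G|\le Cc\lambda^{|\gamma|-3\alpha}$. Since $F$ vanishes where $|\lambda x|\le\lambda^\alpha$, we also have $|\partial^\gamma F|\le Cc\lambda^{|\gamma|-4\alpha}$. Thus $G\in\Sol_\infty(\cP,3\alpha)$ and $F\in\N_\infty(4\alpha,\cD)$. Moreover,
\[
G(0)-F(0)=c\lambda^{-3\alpha},\qquad\|G-F\|_\cD^2\le Cc^2\lambda^{-6\alpha-4+\alpha}.
\]
Take $\lambda=\e^{-2/(5\alpha+4)}$ and apply (\ref{two}).\epr

\paragraph*{Proof of Theorem~\ref{th:ridge}.}
1$^0$. For each $s\in\{1,\dots,d\}$ take a $2^{-j_*}$--net, in operator norm, of the $s\times d$ matrices with orthonormal rows. For $A'$ in this net, and with $c=1/(8J\ell)$, put
\[
B_j=\{h\in\R^d:\ |h|\le c,\ |A'h|\le c2^{-j/s}\},\qquad
I-K_j=\frac{(-1)^\ell}{{\rm vol}\,B_j}\int_{B_j}\Delta_h^\ell\,dh .
\]
The kernel $K_j$ is a fixed linear combination of uniform densities on $\ell$ dilates of the convex set $B_j$, and ${\rm vol}\,B_j\asymp2^{-j}$. So (K) holds, and the kernels are bounded in $\rL_1$. A product of at most $2J$ operators $I-K_j$, evaluated on $\cD_0$, involves only points where $\chi=1$.

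Let $G(x)=\chi(x)f(Ax)$ with $f\in\N_q(\beta,\R^s)$, and let $A'$ be the net point nearest to $A$. Then $|Ah|\le2^{-j/s}$ on $B_j$. At the points involved, $\Delta_h^\ell G(x)=(\Delta^\ell_{Ah}f)(Ax)$. The Besov embedding theorem \cite{triebel} gives $\sup|f|\le C$ and $\sup|\Delta_h^\ell f|\le C|h|^{\beta-s/q}$. Therefore $G$ is of type $(K,\beta/s,q,C)$, with $C$ independent of $A$. Theorem~\ref{th:key} gives the upper bound.

2$^0$. For the lower bound keep a single summand $Lf(A_ix)$, with $f$ supported in a small fixed cube about the origin. Uniformly in $A_i$, the $\rL_2(\cD)$ and $\rL_p(\cD_0)$ distances between such functions are comparable to those between the functions $f$. The classical lower bound $c\varphi(\e;\beta_i/s_i,q_i)$ for an $s_i$--variate Nikol'skii ball \cite{DJKP,lepski15} therefore applies.\epr

\section*{Appendix}
\paragraph*{Proof of Lemma~\ref{lem:vol}.}
We use two results on globally subanalytic functions.
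\begin{itemize}
\item The volume of the fibers of a bounded--fiber semialgebraic family is, on finitely many subanalytic pieces, a polynomial in globally subanalytic functions of the parameters and in their logarithms \cite{CLR}.
\item On each cell of a finite subanalytic partition, a globally subanalytic $f(R,\lambda)$ equals $a(R)|\lambda-b(R)|^rU(R,\lambda)$. Here $r$ is rational, $a$ and $b$ are globally subanalytic, and $U$ lies between two positive constants \cite{LR}.
\end{itemize}
A globally subanalytic function of one variable is eventually zero or asymptotic to a multiple of a rational power. So for large $C$ the region $\Omega=\{R\ge C,\ \lambda\ge R^C\}$ lies in one cell, and on $\Omega$ either $f\equiv0$ or $|f|\asymp R^u\lambda^r$ with rational $u,r$. In the second case $\ln|f|-u\ln R-r\ln\lambda$ is again globally subanalytic, since it uses the logarithm only on a compact interval. After increasing $C$, we thus have on $\Omega$ a finite sum
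\[
v(R,\lambda)=\sum_{(i,j)}f_{ij}(R,\lambda)\ln^iR\,\ln^j\lambda,\qquad|f_{ij}|\asymp R^{u_{ij}}\lambda^{r_{ij}} .
\]
The sum is nonempty because $V\ne\emptyset$.

Let $(s,t)$ be the lexicographically largest pair $(r_{ij},j)$. The upper bound on $\Omega$ follows. The terms with $(r_{ij},j)=(s,t)$ have different $i$, so for a large fixed $R=R_0$ one of them dominates the sum of the others. This gives the lower bound, and shows that $0\le s\le d$. Outside $\Omega$ the upper bound follows from $v\le C\lambda^d$ and monotonicity in $R$.

Finally, if $s>0$, the semialgebraic set $\{\rho\le R_0\}$ has an unbounded connected component. Its unit neighborhood shows that $v(R_0+1,\lambda)\ge c\lambda$ for large $\lambda$. Hence $s\ge1$.\epr

\paragraph*{Proof of Lemma~\ref{lem:alg}.}
We use the following standard facts \cite{heintz,kollar}. Degree does not increase under projection. A proper irreducible variety of degree $g$ lies in a hypersurface of degree at most $g$. The sum of the degrees of the irreducible components of $V$ is bounded in terms of $d$ and $m$. Every polynomial vanishing on $V$ has a power in ${\cal I}$, with exponent bounded in terms of $d$ and $m$.

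1$^0$. Let $X\subset\C^n$ be irreducible, of degree at most $g$, and disjoint from the open unit ball. We claim that some polynomial of degree at most $g$ vanishes on $X$ and has no zero in a ball of radius $c(n,g)$ about the origin.

If $\dim X=n-1$, take its defining polynomial. Otherwise the closure of the cone $\C\cdot X$ is a proper variety of degree at most $g$. So a nonzero homogeneous polynomial $H$ of degree at most $g$ vanishes on it. Let $z$ maximize $|H|$ on the unit sphere. Since all norms on polynomials of degree at most $g$ are equivalent, $H$ has no zero within distance $c$ of $z$. Hence the orthogonal projection $\pi$ along $z$ satisfies $|\pi x|\ge c|x|$ on $X$. In particular $\pi$ is proper on $X$. So $\pi X$ is a closed irreducible variety in $\C^{n-1}$, of degree at most $g$, that avoids the ball of radius $c$. The claim follows by rescaling and induction on $n$.

2$^0$. Translate $k$ to the origin and divide by $\rho(k)$. Apply the claim to each component of $V$, multiply the polynomials, and raise the product to a bounded power. This gives $Q\in{\cal I}$ of degree at most $\mu(d,m)$ with no zero within distance $c\rho(k)$ of $k$. Normalize it by $Q(k)=1$. Factoring $Q$ on complex lines through $k$ shows that $|Q|\le2^\mu$ on that ball. Cauchy's inequalities complete the proof.\epr

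\paragraph*{Proof of Lemma~\ref{lem:ker}.}
By (\ref{gevrey}), for each fixed $n$,
\[
\|\partial^\gamma\chi\|_{C^n}\le C_n(\ka/2)^{|\gamma|}(|\gamma|!)^2 .
\]
Part (a) follows from this bound, the definitions, and $(a+b)!\le2^{a+b}a!\,b!$. For (b), apply Minkowski's inequality in $\gamma$ and then Parseval's identity to $G\partial^\gamma\chi$. The second assertion also uses (\ref{jackson}). The remaining series $\sum_\gamma2^{-|\gamma|}$ converges.

In (c), the operator $T$ has no constant term. So $T^n$ is a sum of at most $C^n$ monomials. Each has an order $r\in[n,n\mu]$ and a coefficient of modulus at most $(2C_0)^nR^{-r}$. Since $(r!)^2\le(n\mu)^{2r}\le(c_0^2\mu^2R)^r$, we get
\[
|T^n|_{4\ka}\le C^n\max_{r\ge n}(4\ka c_0^2\mu^2)^r\le2^{-n}
\]
when $c_0$ is small enough.\epr

\paragraph*{Proof of Proposition~\ref{prop:low}.}
We use Fano's lemma \cite{tsybakov} in the following form. If a class contains a large number $N$ of functions at mutual $\rL_p$--distance at least $r$, each with $\|F\|^2_\cD\le\frac14\e^2\ln N$, then its minimax risk is at least $cr$. Complex valued solutions may be used. Their real and imaginary parts are solutions, and estimating the two from independent observations at most doubles the risk.

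1$^0$. For large $\lambda$, Lemma~\ref{lem:vol} provides $n\asymp\lambda^s\ln^t\lambda$ points of $\{|\xi|\le\lambda,\ \rho\le R_0\}$ that are $(2R_0+1)$--separated. Let $\zeta_1,\dots,\zeta_n$ be points of $V$ nearest to them. Their imaginary parts are bounded, and their real parts are $1$--separated. With respect to a smooth cutoff that majorizes the indicator of $\cD$, the Gram matrix of the $e_{\zeta_j}$ has entries $O((1+|{\rm Re}(\zeta_j-\zeta_{j'})|)^{-d-1})$. By Schur's test, the solutions $F_a=\sum_ja_je_{\zeta_j}$ satisfy
\begin{equation}\label{bessel}
\|\partial^\gamma F_a\|_\cD\le C\lambda^{|\gamma|}|a|,\qquad|\gamma|\le\ell .
\end{equation}
Note also that $F\in\N_q(\beta,\cD)$ as soon as $\|\partial^\gamma F\|_{\rL_q(\cD)}\le c\lambda^{|\gamma|-\beta}$ for $|\gamma|\le\ell$, with a small constant $c$.

2$^0$. Let $p,q<\infty$, and let $a\in\R^n$ be standard Gaussian. Since $|e_{\zeta_j}|\asymp1$ on $\cD$,
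\[
\E\|F_a\|_1\ge c\sqrt n,\qquad\E\|\partial^\gamma F_a\|_{\rL_q(\cD)}\le C\lambda^{|\gamma|}\sqrt n .
\]
By (\ref{bessel}), $a\mapsto\|F_a\|_1$ is $C$--Lipschitz. So it falls below half its mean with probability at most $e^{-c'n}$.

Draw $\lfloor e^{c'n/3}\rfloor$ independent copies of $a$. With probability tending to one, the functions $F_a$ are $c\sqrt n$--separated in $\rL_1(\cD_0)$, and hence in $\rL_p(\cD_0)$. By Markov's inequality, with probability at least $1/2$, half of them satisfy $|a|\le C\sqrt n$ and $\|\partial^\gamma F_a\|_{\rL_q(\cD)}\le C\lambda^{|\gamma|}\sqrt n$ for $|\gamma|\le\ell$. Multiply these functions by $b\e$, with a small constant $b$, and choose $\lambda$ so that $\e\sqrt n\asymp\lambda^{-\beta}$. Fano's lemma gives the lower bound $c\e\sqrt n\asymp\psi_\e$.

3$^0$. Let $p=\infty$. For $y\in\cD_0$ put $G_y(x)=\sum_je_{\zeta_j}(x-y)$, so that $G_y(y)=n$. By (\ref{bessel}), the set $\{x\in\cD_0:|G_y(x)|\ge n/2\}$ has measure at most $C/n$. We can therefore choose successively $cn$ points $y_i$ with $|G_{y_i}(y_j)|<n/2$ for $i<j$. The functions $G_{y_i}$ are then $n/2$--separated in the uniform norm.

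Multiply them by $b\e\sqrt{n^{-1}\ln n}$. They lie in $\N_\infty(\beta,\cD)$ if $\e\sqrt{n\ln n}\le\lambda^{-\beta}$. By (\ref{bessel}), they lie in $\N_2(\beta,\cD)$ if $\e\sqrt{\ln n}\le\lambda^{-\beta}$. In either case Fano's lemma gives the lower bound $c\e\sqrt{n\ln n}$. Since $s>0$, the largest admissible $\lambda$ has $\ln n\asymp l_\e$. The bound is then $c\psi_\e$ in the first case and $c\tilde\psi_\e$ in the second.\epr

\end{document}
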